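# The Rigidity Conjecture for Borel quotients of $\mathcal P(\mathbb N)$ is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farah's Rigidity Conjecture asserts that, under the Proper Forcing Axiom, every isomorphism between quotients of $\mathcal P(\mathbb N)$ by Borel ideals lifts to a Boolean homomorphism. It is known for nonpathological $F_\sigma$ ideals and nonpathological analytic P-ideals. We refute its conclusion in ZFC. There are continuum many $F_\sigma$ P-ideals, pairwise incomparable in the Katětov order, whose quotients are isomorphic through isomorphisms with continuous liftings. There is also an $F_\sigma$ P-ideal whose quotient has continuum many automorphisms with continuous liftings, although only the identity lifts to a Boolean homomorphism. The finite theorem behind these examples also answers a question of Björner, Matoušek and Ziegler on $d$-intervals.

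## 1. Introduction

All ideals are proper ideals on countably infinite sets and contain the finite sets. Power sets carry the Cantor topology.

A *lifting* of a homomorphism $\Phi:\mathcal P(Y)/\mathcal I\to\mathcal P(Z)/\mathcal J$ is a map $F:\mathcal P(Y)\to\mathcal P(Z)$ with $\Phi[A]=[F(A)]$ for all $A$. We call $\Phi$ *trivial* if it has a lifting that is a Boolean homomorphism. The basic examples are the *completely additive* liftings $A\mapsto h^{-1}A$, where $h:Z\to Y$.

We write $\mathcal I\le_K\mathcal J$ (the *Katětov order*) if some $h:Z\to Y$ satisfies $h^{-1}A\in\mathcal J$ for all $A\in\mathcal I$. Two ideals are *Rudin–Keisler isomorphic* if a bijection between sets in their dual filters carries one to the other. Such ideals are Katětov equivalent.

### The conjecture and previous results

Shelah [19] proved it consistent that all automorphisms of $\mathcal P(\mathbb N)/\mathrm{Fin}$ are trivial, and Shelah and Steprāns [20] derived this from the Proper Forcing Axiom (PFA). Farah's **Rigidity Conjecture** [6] states that PFA implies that every isomorphism between quotients over Borel ideals is trivial. Its aim is to recover an ideal, up to Rudin–Keisler isomorphism, from its quotient. Farah and Shelah [9, §1] split it into two statements about such isomorphisms.

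- **(RC1)** PFA implies that every isomorphism has a continuous lifting.
- **(RC2)** Every isomorphism with a continuous lifting is trivial.

The main earlier results are as follows; see [8] for a survey.

- Farah [4, 5] proved (RC1) for a class containing all $F_\sigma$ ideals and all analytic P-ideals. In [7] he weakened PFA to $\mathrm{OCA_T}+\mathrm{MA}(\sigma\text{-linked})$. The conclusion of (RC1) for all Borel ideals is consistent relative to a measurable cardinal [9].
- (RC2) holds when the target ideal is a nonpathological analytic P-ideal (Farah [4, Theorem 1.9.1]). It also holds for nonpathological $F_\sigma$ ideals and several further classes (Kanovei and Reeken [13, 14]). Here *nonpathological* means that the ideal can be defined by a lower semicontinuous submeasure that is a supremum of measures.
- The analogue of (RC2) for arbitrary homomorphisms, raised by Todorčević [21], fails for a pathological ideal (Farah [3, 4]). This left the case of isomorphisms open; see [9, §1].

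The scope of the nonpathology hypothesis is now well understood. Filipów and Tryba [10, Theorem 11.2] showed that nonpathological $F_\sigma$ ideals are intersections of summable ideals, and Leonetti [15] proved the converse. It was not known whether rigidity needs this hypothesis at all.

### New results

All our results are theorems of ZFC.

**Theorem A.** *There are tall $F_\sigma$ P-ideals $\mathcal I_S$ on countable sets $Z_S$, for $S\subseteq\mathbb N$, such that the following hold for all $S,T\subseteq\mathbb N$.*

1. *There is an isomorphism $\mathcal P(Z_S)/\mathcal I_S\to\mathcal P(Z_T)/\mathcal I_T$ with a continuous lifting.*
2. *$\mathcal I_S\le_K\mathcal I_T$ if and only if $S\setminus T$ is finite.*
3. *If $S\setminus T$ is infinite, then no isomorphism $\mathcal P(Z_S)/\mathcal I_S\to\mathcal P(Z_T)/\mathcal I_T$ is trivial.*

Thus (RC2) is false, and the conclusion of the Rigidity Conjecture fails in every model of ZFC. Letting $S$ range over an almost disjoint family of size continuum gives continuum many pairwise Katětov-incomparable ideals with the same quotient. In particular, no consistent extension of ZFC makes the quotient determine the ideal, even among $F_\sigma$ P-ideals.

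**Theorem B.** *There is an $F_\sigma$ P-ideal whose quotient has continuum many automorphisms with continuous liftings, while its only trivial automorphism is the identity.*

Both theorems rest on a finite statement. Write $[m]=\{1,\dots,m\}$.

**Theorem C.** *For all $k,s\ge1$ there is a finite nonempty set $X$ with the following property. Let $E=X\times[2^ks]$ and let $\pi:E\to X$ be the projection. There is a map $G:\mathcal P(E)\to\mathcal P(X)$ such that, for all $C_1,\dots,C_k\subseteq E$, some fibre of $\pi$ contains at least $s$ points outside*
$$\bigcup_{i\le k}\bigl(C_i\,\triangle\,\pi^{-1}G(C_i)\bigr).$$

Theorem C lets us declare all the error sets $C\triangle\pi^{-1}G(C)$ small, together with all sets on which $\pi$ is injective, without making $E$ small. Then $\pi$ induces an isomorphism of quotients, although it is injective on no large set.

We prove Theorem C in §2. In §3 we add random small sets to exclude all other maps between the ideals. Theorems A and B follow in §4, and §5 gives the application to $d$-intervals. The use of covering numbers as submeasures follows Mazur [17], and the passage from finite approximate homomorphisms to quotients follows Farah [3, 4]. The proofs are self-contained.

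## 2. Proof of the finite theorem

We identify subsets of $X\times[m]$ with *colourings* $c:X\times[m]\to\{0,1\}$. A *rule* on $X\times[m]$ is a map $G$ assigning to each colouring $c$ a function $G(c):X\to\{0,1\}$. Its agreement set is
$$\operatorname{Ag}(G,c)=\{(x,a):c(x,a)=G(c)(x)\}.$$
A set is *$s$-thick* if it has at least $s$ points in some fibre $\{x\}\times[m]$. Theorem C asks for a rule such that any $k$ of its agreement sets have $s$-thick intersection.

The first lemma is due to Anbalagan, Huang, Lovett, Norin, Vetta and Wu [1]. We include a direct proof.

**Lemma 2.1.** *For all $k,L\ge1$ there is a finite nonempty directed graph $V$ such that:*

- *there is no closed directed walk of length between $1$ and $k$;*
- *for every $\Lambda\subseteq V$ with $|\Lambda|\le L$ there is $v\in V$ with $u\to v$ for all $u\in\Lambda$.*

*Proof.* Fix $N>L+L^2+\dots+L^k$. The vertices are the tuples $v=(v_0,\dots,v_{k-1})$ of subsets of $[N]$ with $|v_0|=1$ and $|v_l|\le L^l$. Put $u\to v$ if
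$$u_l\subseteq v_{l+1}\quad(0\le l<k-1)\qquad\text{and}\qquad v_0\cap u_l=\emptyset\quad(0\le l<k).$$

Given $\Lambda$, let $v_{l+1}=\bigcup_{u\in\Lambda}u_l$. By the choice of $N$, there is a singleton $v_0$ disjoint from every $u_l$ with $u\in\Lambda$. This proves the second property.

Suppose that $w^0\to w^1\to\dots\to w^{r-1}\to w^0$ with $1\le r\le k$. The first $r-1$ arrows give $w^0_0\subseteq w^{r-1}_{r-1}$. The last arrow says that these sets are disjoint, which is impossible since $w^0_0\ne\emptyset$. ∎

In the next lemma it is essential that the bound does not depend on $V$.

**Lemma 2.2.** *Let $Q,V$ be finite nonempty sets, let $r\ge1$, and let $o:Q^V\to Q$ be any function. There is $\Lambda\subseteq V$ with $|\Lambda|\le r|Q|$ such that, for every $T\subseteq V\setminus\Lambda$ with $|T|\le r$, some $g\in Q^V$ satisfies*
$$g(v)=o(g)\quad\text{for all }v\in T.$$

*Proof.* Call a set $T\subseteq V$ of size at most $r$ *bad* if there is no such $g$. Bad sets are nonempty.

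There cannot be pairwise disjoint bad sets $T_q$ indexed by all $q\in Q$. Indeed, choose $g$ with constant value $q$ on each $T_q$. Then $g$ shows that $T_{o(g)}$ is not bad.

So a maximal disjoint family of bad sets has fewer than $|Q|$ members. Let $\Lambda$ be its union. ∎

We first prove a version of Theorem C in which each of the $k$ colourings has its own rule.

**Proposition 2.3.** *For all $k,s\ge1$ there are a finite nonempty set $X$ and rules $G_1,\dots,G_k$ on $X\times[2^ks]$ such that $\bigcap_{j\le k}\operatorname{Ag}(G_j,c_j)$ is $s$-thick for all colourings $c_1,\dots,c_k$.*

*Proof.* Fix $s$ and use induction on $k$. For $k=1$, let $X$ be a singleton and let $G_1$ choose a majority colour.

Let $k\ge2$ and $m=2^{k-1}s$. The induction hypothesis gives a set $Y$ and $k-1$ rules on $Y\times[m]$. For each $i\in[k]$, index these rules as $(H^i_j)_{j\in[k]\setminus\{i\}}$.

Let $Q$ be the set of all families $q=(q_y)_{y\in Y}$ of injections $q_y:[m]\to[2m]$. Take $V$ from Lemma 2.1 for $k$ and $L=(k-1)|Q|$. Put
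$$X=[k]\times Q^V\times Y.$$
For a colouring $c$ of $X\times[2m]$, and for $i\in[k]$, $g\in Q^V$ and $q\in Q$, define a colouring of $Y\times[m]$ by
$$c^{i,g,q}(y,a)=c\bigl((i,g,y),q_y(a)\bigr).$$

*The rules.* For each $j\in[k]$ and each colouring $c$, we define $G_j(c)$ in three steps. All choices are fixed once for each pair $(j,c)$.

1. Every fibre contains $m$ points of the same colour. So for each $g\in Q^V$ we can choose $o(g)\in Q$ such that $c^{j,g,o(g)}(y,\cdot)$ is constant for every $y\in Y$. Let $G_j(c)(j,g,y)$ be this constant.
2. Apply Lemma 2.2 to the function $o$, with $r=k-1$. This gives $\Lambda\subseteq V$ with $|\Lambda|\le L$. Choose $v\in V$ with $u\to v$ for all $u\in\Lambda$.
3. For $i\ne j$, put
$$G_j(c)(i,g,y)=H^i_j\bigl(c^{i,g,g(v)}\bigr)(y).$$

*Verification.* Let $c_1,\dots,c_k$ be colourings, and let $o_j,\Lambda_j,v_j$ be the objects chosen for $(j,c_j)$.

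There is an $i$ such that $\Lambda_i$ contains none of $v_1,\dots,v_k$. Otherwise there is $f:[k]\to[k]$ with $v_{f(i)}\in\Lambda_i$, and hence $v_{f(i)}\to v_i$, for all $i$. A cycle of $f$ then gives a closed walk of length at most $k$ in $V$.

Fix such an $i$. By the choice of $\Lambda_i$, there is $g\in Q^V$ such that
$$g(v_j)=o_i(g)=:q\qquad\text{for all }j\ne i.$$
Apply the induction hypothesis to the colourings $c_j^{i,g,q}$ for $j\ne i$. We obtain $y\in Y$ and a set $P\subseteq[m]$ of size $s$ such that
$$c_j^{i,g,q}(y,a)=H^i_j\bigl(c_j^{i,g,q}\bigr)(y)\qquad(a\in P,\ j\ne i).$$

The $s$ points $\bigl((i,g,y),q_y(a)\bigr)$, for $a\in P$, are distinct and lie in one fibre. By step 3 they belong to $\operatorname{Ag}(G_j,c_j)$ for every $j\ne i$. By step 1 they belong to $\operatorname{Ag}(G_i,c_i)$. ∎

The passage to a single rule is modelled on the induction on levels in the sumset constructions of Haight and Ruzsa [11, 18].

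**Proof of Theorem C.** We use induction on $k$, for all $s$ simultaneously. The case $k=1$ is Proposition 2.3.

Let $k\ge2$ and $m=2^ks$. The induction hypothesis for $(k-1,2s)$ gives a rule $G'$ on $X'\times[m]$. Proposition 2.3 for $(k,s)$ gives rules $G_1,\dots,G_k$ on $Y\times[m]$. Let $\mathcal T$ be the set of $k$-tuples of pairwise distinct colourings of $X'\times[m]$, and put
$$X=X'\sqcup(\mathcal T\times Y).$$

Let $c$ be a colouring of $X\times[m]$, and let $c'$ be its restriction to $X'\times[m]$. On $X'$, let $G(c)=G'(c')$. For $t=(t_1,\dots,t_k)\in\mathcal T$, define $G(c)$ on $\{t\}\times Y$ as follows. If $c'=t_i$, apply $G_i$ to the restriction of $c$ to $\{t\}\times Y\times[m]$. If $c'$ is not an entry of $t$, apply $G_1$ to that restriction.

Let $c_1,\dots,c_k$ be colourings. If $c_1',\dots,c_k'$ take at most $k-1$ distinct values, then $\bigcap_i\operatorname{Ag}(G,c_i)$ is already $s$-thick over $X'$. Otherwise $t=(c_1',\dots,c_k')$ belongs to $\mathcal T$. Over $\{t\}\times Y$, the rule applied to $c_i$ is then $G_i$, so the intersection is $s$-thick there. ∎

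## 3. Rigid finite submeasures

A *submeasure* is a nonnegative, monotone, subadditive set function that vanishes at $\emptyset$. For $\mu:X\to[0,\infty]$ we write $\mu(B)=\sum_{x\in B}\mu(x)$.

**Proposition 3.1.** *Let $\varepsilon>0$ and let $M\ge4$ be an integer. There are a finite set $E=X\times[m]$ with projection $\pi:E\to X$, a map $G:\mathcal P(E)\to\mathcal P(X)$, and a submeasure $\varphi$ on $E$ with $\varphi(E)=1$, satisfying the conditions below. Call $B\subseteq X$* light *if $\varphi(\pi^{-1}B)\le\varepsilon$.*

- **(a)** *$\varphi(C\triangle\pi^{-1}G(C))\le\varepsilon$ for every $C\subseteq E$.*
- **(b)** *If $\pi$ is injective on $C$, then $\varphi(C)\le\varepsilon$. Every $B\subseteq X$ with $|B|\le M$ is light.*
- **(c)** *$\varphi(C_1\cup\dots\cup C_M)\le\max_i\varphi(C_i)+\varepsilon$ for all $C_1,\dots,C_M\subseteq E$.*
- **(d)** *For every $\mu:X\to[0,\infty]$ there is a light $B$ with $\mu(B)\ge\mu(X)/3$.*
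- **(e)** *For every partial map $\sigma$ from $E$ to $X$ there is a light $B$ such that*
$$\varphi(\sigma^{-1}A\setminus\pi^{-1}A)\le\varphi(\sigma^{-1}B)+\varepsilon\qquad\text{for all }A\subseteq X.$$

*Proof.* Choose an integer $K$ with $\log M\le\varepsilon\log(1+K)$. Theorem C, with $k=K$ and $s=K+1$, gives a rule $G_0$ on $X_0\times[m]$. These objects stay fixed. For a large integer $w$, put
$$X=[KM+1]\times[w]\times X_0,\qquad n=|X|,\qquad t=n^2,\qquad N=2Kt^2+1.$$
We call the $(KM+1)w$ copies of $X_0$ *slices*. Let $G$ act as $G_0$ on each slice separately.

The *basic sets* are the following subsets of $E$:

- the error sets $C\triangle\pi^{-1}G(C)$;
- the sets on which $\pi$ is injective;
- the sets $\pi^{-1}F$ with $|F|\le M$.

Choose independent, uniformly random sets $B_1,\dots,B_N\subseteq X$. For $R\subseteq[N]$, an *$R$-generator* is a basic set or a set $\pi^{-1}B_j$ with $j\in R$. Define
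$$\psi_R(C)=\min\bigl\{K,\ \text{the least number of $R$-generators covering }C\bigr\}.$$
Each $\psi_R$ is a submeasure. Write $\psi=\psi_{[N]}$, so that $\psi\le\psi_R$.

We show that each of the following three statements holds with probability tending to $1$ as $w\to\infty$.

**(I)** *Every $x\in X$ lies in at least $N/3$ of the sets $B_i$.*

By Chebyshev's inequality and a union bound, the probability of failure is at most $9n/N$, which tends to $0$.

**(II)** $\psi(E)=K$.

Given at most $K$ indices, each slice misses all the corresponding $B_i$ with probability at least $2^{-K|X_0|}$, independently of the other slices. The slices form $KM+1$ groups of size $w$. Hence, outside an event of probability at most
$$N^K(KM+1)\bigl(1-2^{-K|X_0|}\bigr)^w,$$
every union of at most $K$ of the $B_i$ misses at least $KM+1$ slices. This bound tends to $0$, since $N$ is polynomial in $w$.

Now take any $K$ generators. Those of the form $\pi^{-1}F$ with $|F|\le M$ involve at most $KM$ slices. So there is a slice avoided both by these sets $F$ and by the chosen $B_i$. By Theorem C, some fibre over this slice has $K+1$ points outside the chosen error sets. The chosen sets on which $\pi$ is injective cover at most $K$ of these points. Thus the $K$ generators do not cover $E$.

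**(III)** *For every partial map $\sigma$ from $E$ to $X$ there is $i\in[N]$ such that*
$$\psi(\sigma^{-1}A\setminus\pi^{-1}A)\le4\,\psi(\sigma^{-1}B_i)\qquad\text{for all }A\subseteq X.$$

Fix $\sigma$, and write
$$\partial A=\sigma^{-1}A\setminus\pi^{-1}A,\qquad d_R=\max_{A\subseteq X}\psi_R(\partial A),\qquad d=d_{[N]}.$$
If $A$ separates $\sigma(e)$ from $\pi(e)$, then for any $B$ either $B$ or $A\triangle B$ separates them. Therefore
$$\partial A\subseteq\partial B\cup\partial(X\setminus B)\cup\partial(A\triangle B)\cup\partial\bigl(X\setminus(A\triangle B)\bigr).$$

Fix $(B_j)_{j\in R}$ and take $A$ attaining $d_R$. At least one of the four sets on the right has $\psi_R$-value at least $d_R/4$. For uniformly random $B$, these four sets have the same distribution. Hence
$$\Pr_B\bigl[\psi_R(\partial B)<d_R/4\bigr]\le3/4.$$

For $T\subseteq[N]$ with $|T|=t$, put $R=[N]\setminus T$. Let $\Omega_T$ be the event that $\psi_R(\partial B_i)<d_R/4$ for all $i\in T$. Conditioning on $(B_j)_{j\in R}$ and using independence gives
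$$\Pr(\Omega_T)\le(3/4)^t.\tag{1}$$

Consider an outcome in which (III) fails for $\sigma$. Then $\psi(\sigma^{-1}B_i)<d/4<K$ for every $i$. For each $i$, fix a cover of $\sigma^{-1}B_i$ by $\psi(\sigma^{-1}B_i)$ generators. Let $\Gamma_i$ be the set of indices $j\ne i$ used in this cover, choosing one index for each non-basic generator. Then $|\Gamma_i|\le K$.

Call $T$ *free* if $\Gamma_i\cap T=\emptyset$ for all $i\in T$. The proportion of $t$-subsets of $[N]$ that are not free is at most
$$NK\cdot\frac{t(t-1)}{N(N-1)}\le\frac12.$$
Suppose that $T$ is free and $i\in T$. Deleting $\pi^{-1}B_i$ from the $i$th cover, if it occurs, leaves a cover of $\partial B_i$ by $R$-generators. Thus
$$\psi_R(\partial B_i)\le\psi(\sigma^{-1}B_i)<d/4\le d_R/4.$$

So whenever (III) fails for $\sigma$, at least half of the events $\Omega_T$ occur. By (1) and Markov's inequality, this has probability at most $2(3/4)^t$. There are $(n+1)^{mn}$ partial maps $\sigma$. Since $m$ is fixed,
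$$2(n+1)^{mn}(3/4)^{n^2}\longrightarrow0.$$
This proves the assertion about (III).

*Conclusion.* Fix $w$ and an outcome satisfying (I)–(III). Define
$$\varphi(C)=\frac{\log(1+\psi(C))}{\log(1+K)}.$$
This is a submeasure, because $1+a+b\le(1+a)(1+b)$ for $a,b\ge0$. By (II), $\varphi(E)=1$.

Every generator has $\varphi$-value at most $\varepsilon$. This gives (a) and (b), and shows that each $B_i$ is light. By (I), $\sum_i\mu(B_i)\ge N\mu(X)/3$, which gives (d).

Finally, $\psi(C)\le M\psi(C')$ implies $\varphi(C)\le\varphi(C')+\varepsilon$. Together with the subadditivity of $\psi$ this gives (c), and together with (III) and $M\ge4$ it gives (e). ∎

## 4. The ideals

### Construction

Let $\mathbb N=\{1,2,\dots\}$. Recursively choose $X_n,E_n,G_n,\varphi_n$ by Proposition 3.1, with
$$\varepsilon=2^{-n},\qquad M=M_n:=4+\sum_{l<n}|E_l|.$$
We regard all the sets $X_n$ and $E_n$ as pairwise disjoint. From now on let
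$$X=\bigsqcup_nX_n,\qquad E=\bigsqcup_nE_n,$$
and let $\pi:E\to X$ be the union of the projections. For $C\subseteq E$, put
$$G(C)=\bigcup_nG_n(C\cap E_n),\qquad\varphi(C)=\sum_n\varphi_n(C\cap E_n).$$
The map $G$ is continuous. Define
$$\mathcal J=\{C\subseteq E:\varphi(C)<\infty\},\qquad\mathcal I=\{A\subseteq X:\pi^{-1}A\in\mathcal J\}.$$
Proposition 3.1 immediately gives the following facts.

- **(F1)** $C\triangle\pi^{-1}G(C)\in\mathcal J$ for every $C\subseteq E$.
- **(F2)** If $\pi$ is injective on $C$, then $C\in\mathcal J$.
- **(F3)** If each $B_n\subseteq X_n$ is light, then $\bigcup_nB_n\in\mathcal I$.
- **(F4)** If $U\subseteq\mathbb N$ is infinite, then $\bigcup_{n\in U}X_n\notin\mathcal I$.

On $X\sqcup E$, let
$$\mathcal L=\{C:C\cap X\in\mathcal I\text{ and }C\cap E\in\mathcal J\}.$$
This will be the ideal of Theorem B. The ideals of Theorem A are its restrictions:
$$Z_S=\bigcup_{n\in S}E_n\ \cup\ \bigcup_{n\notin S}X_n,\qquad\mathcal I_S=\mathcal L\cap\mathcal P(Z_S).$$

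Each of these is a *block ideal*. By this we mean an ideal $\{A:\nu(A)<\infty\}$, where $\nu(A)=\sum_n\nu_n(A\cap Y_n)$, the finite sets $Y_n$ partition the underlying set, and each $\nu_n$ is a finite-valued submeasure on $Y_n$.

A block ideal is $F_\sigma$, since the sets $\{A:\nu(A)\le r\}$ are closed. It is also a P-ideal: given members $A_j$, remove finite sets to make $\nu(A_j)\le2^{-j}$, and take the union. Our ideals are tall, because every point of the $n$th block has submeasure at most $2^{-n}$.

### Maps between the ideals

A partial map between two sets carrying ideals is a *Katětov map* if the preimage of every member of the target ideal belongs to the source ideal. Restrictions and compositions of Katětov maps are Katětov maps, and $\pi$ is one.

**Lemma 4.1.** *Let $\sigma$ be a partial Katětov map from $(E,\mathcal J)$ to $(X,\mathcal I)$, with domain $D$. Then*
$$\sigma^{-1}A\ \triangle\ (D\cap\pi^{-1}A)\in\mathcal J\qquad\text{for all }A\subseteq X.$$

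*Proof.* It suffices to show that $\sigma^{-1}A\setminus\pi^{-1}A\in\mathcal J$ for every $A$, since this can also be applied to $X\setminus A$.

Split $D$ into three sets $D^\uparrow,D^\downarrow,D^=$. A point $e\in E_n$ with $\sigma(e)\in X_l$ belongs to them according as $l>n$, $l<n$ or $l=n$.

*The set $D^\uparrow$.* The set $\sigma[D^\uparrow]\cap X_n$ has at most $\sum_{l<n}|E_l|\le M_n$ points, so it is light by (b). By (F3), $\sigma[D^\uparrow]\in\mathcal I$. Hence $D^\uparrow\in\mathcal J$.

*The set $D^\downarrow$.* This set misses $E_1$. For $n\ge2$, the set $D^\downarrow\cap E_n$ is the union of the sets $E_n\cap\sigma^{-1}\{x\}$ with $x\in\bigcup_{l<n}X_l$. There are at most $M_n$ of these. By (c), there is a point $x_n$ such that
$$a_n:=\varphi_n\bigl(E_n\cap\sigma^{-1}\{x_n\}\bigr)\ge\varphi_n(D^\downarrow\cap E_n)-2^{-n}.$$
Define $\mu:X\to[0,\infty]$ by $\mu(x)=\sum_{n:\,x_n=x}a_n$. Then $\mu(B)\le\varphi(\sigma^{-1}B)$ for every $B\subseteq X$. Applying (d) in each block and using (F3), we find $B\in\mathcal I$ with $\mu(B)\ge\mu(X)/3$. Therefore
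$$\varphi(D^\downarrow)\le1+\sum_na_n=1+\mu(X)\le1+3\varphi(\sigma^{-1}B)<\infty.$$

*The set $D^=$.* Apply (e) to the restriction of $\sigma$ to $D^=\cap E_n$, obtaining a light set $B'_n\subseteq X_n$. Then $B'=\bigcup_nB'_n\in\mathcal I$. Summing over $n$ gives, for every $A\subseteq X$,
$$\varphi\bigl(D^=\cap(\sigma^{-1}A\setminus\pi^{-1}A)\bigr)\le\varphi(\sigma^{-1}B')+1<\infty.$$

The three cases together prove the lemma. ∎

**Lemma 4.2.**

1. *If $\tau$ is a partial Katětov map from $(X,\mathcal I)$ to itself, then $\{x\in\operatorname{dom}\tau:\tau(x)\ne x\}\in\mathcal I$.*
2. *If $h$ is a partial Katětov map from $(X,\mathcal I)$ to $(E,\mathcal J)$, then $\operatorname{dom}h\in\mathcal I$.*

*Proof.* (1) Lemma 4.1, applied to $\tau\circ\pi$, shows that $\tau^{-1}A\setminus A\in\mathcal I$ for every $A\subseteq X$.

We now use the standard three-set argument. Join $x$ to $\tau(x)$ whenever these points differ. Every finite subgraph has no more edges than vertices, so it has a vertex of degree at most $2$. By induction and compactness, the graph has a proper colouring with three classes $A_1,A_2,A_3$. The points moved by $\tau$ lie in $\bigcup_{i\le3}(\tau^{-1}A_i\setminus A_i)$, which belongs to $\mathcal I$.

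(2) Let $F$ be the set of fixed points of $\pi\circ h$. By (1), $\operatorname{dom}h\setminus F\in\mathcal I$. The map $\pi$ is injective on $h[F]$, so $h[F]\in\mathcal J$ by (F2). Since $h$ is a Katětov map, $F\in\mathcal I$. ∎

The next lemma reduces arbitrary homomorphic liftings to completely additive ones.

**Lemma 4.3.** *Let $\mathcal K$ be a block ideal on $Y$ and let $\mathcal K'$ be an ideal on $Z$. Every trivial isomorphism $\Phi:\mathcal P(Y)/\mathcal K\to\mathcal P(Z)/\mathcal K'$ has a lifting $A\mapsto h^{-1}A$ with $h:Z\to Y$. In particular, $h$ is a Katětov map and $\mathcal K\le_K\mathcal K'$.*

*Proof.* Let $H$ be a Boolean homomorphism lifting $\Phi$. For each $z\in H(Y)$, the family $\mathcal U_z=\{A:z\in H(A)\}$ is an ultrafilter on $Y$. Let $P$ be the set of those $z$ for which $\mathcal U_z$ is principal.

Suppose that $Z\setminus P\notin\mathcal K'$. Choose $A\notin\mathcal K$ with $\Phi[A]=[Z\setminus P]$. The series $\sum_n\nu_n(A\cap Y_n)$ diverges, so $\mathbb N$ splits into finite intervals on each of which the sum is at least $1$. Take unions of the corresponding finite pieces of $A$ along an uncountable almost disjoint family. This gives uncountably many subsets of $A$, none in $\mathcal K$, with pairwise finite intersections.

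A nonprincipal ultrafilter contains at most one of these subsets. Since $Z$ is countable, one of them, say $A'$, satisfies $H(A')\subseteq P$. Then $\Phi[A']\le[P]\wedge[Z\setminus P]=0$, contradicting the injectivity of $\Phi$.

Hence $Z\setminus P\in\mathcal K'$. For $z\in P$, let $h(z)$ be the point generating $\mathcal U_z$. Define $h$ arbitrarily elsewhere. ∎

Let $\rho:X\sqcup E\to X$ be the identity on $X$ and $\pi$ on $E$. It is a Katětov map from $(X\sqcup E,\mathcal L)$ to $(X,\mathcal I)$.

### Proof of Theorem A

(1) For $A\subseteq X$, we have $Z_S\cap\rho^{-1}A\in\mathcal I_S$ if and only if $A\in\mathcal I$. Hence
$$\Theta_S[A]=[Z_S\cap\rho^{-1}A]$$
defines an embedding $\mathcal P(X)/\mathcal I\to\mathcal P(Z_S)/\mathcal I_S$. For $C\subseteq Z_S$, put
$$F_S(C)=(C\cap X)\cup\bigcup_{n\in S}G_n(C\cap E_n).$$
By (F1), $\Theta_S[F_S(C)]=[C]$. So $\Theta_S$ is an isomorphism, and $F_S$ is a continuous lifting of its inverse. The isomorphism $\Theta_T\Theta_S^{-1}$ therefore has the continuous lifting $C\mapsto Z_T\cap\rho^{-1}F_S(C)$.

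(2) Suppose that $S\setminus T$ is finite. Define $h:Z_T\to Z_S$ to be the identity on the common blocks and $\pi$ on $E_n$ for $n\in T\setminus S$. Define it arbitrarily on the finitely many remaining points. This is a Katětov map.

Conversely, suppose that $U=S\setminus T$ is infinite and that $h:Z_T\to Z_S$ is a Katětov map. The set $X_U=\bigcup_{n\in U}X_n$ is contained in $Z_T$ and disjoint from $Z_S$.

The restriction of $h$ to $X_U\cap h^{-1}X$ is a partial Katětov map from $X$ to $X$ without fixed points. Its restriction to $X_U\cap h^{-1}E$ is a partial Katětov map from $X$ to $E$. By Lemma 4.2, both domains belong to $\mathcal I$. Thus $X_U\in\mathcal I$, contradicting (F4).

(3) This follows from (2) and Lemma 4.3. ∎

### Proof of Theorem B

Let $\mathbb B=\mathcal P(X)/\mathcal I$. By (F4), $\mathbb B$ has cardinality continuum. By (F1), the map
$$([A],[A'])\longmapsto[A\cup\pi^{-1}A']$$
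identifies $\mathbb B\times\mathbb B$ with $\mathcal P(X\sqcup E)/\mathcal L$. Its inverse is induced by the continuous map $C\mapsto(C\cap X,\,G(C\cap E))$.

For $b\in\mathbb B$, exchange the two coordinates below $b$:
$$(u,v)\longmapsto\bigl((u\wedge\neg b)\vee(v\wedge b),\ (v\wedge\neg b)\vee(u\wedge b)\bigr).$$
This is an automorphism. It has a continuous lifting, obtained by fixing a representative of $b$ and using the two maps above. It sends $(1,0)$ to $(\neg b,b)$, so different $b$ give different automorphisms.

Now let $\Phi$ be any trivial automorphism. By Lemma 4.3 it is induced by a Katětov map $h$ from $X\sqcup E$ to itself. Apply Lemma 4.1 to $\rho\circ h$ on $E$, and Lemma 4.2(1) to $\rho\circ h$ on $X$. We obtain
$$h^{-1}\rho^{-1}A\ \triangle\ \rho^{-1}A\in\mathcal L\qquad\text{for all }A\subseteq X.$$
This says that $\Phi(u,u)=(u,u)$ for all $u\in\mathbb B$.

By Lemma 4.2(2), $X\cap h^{-1}E\in\mathcal I$. So $\Phi(0,1)=(0,b)$ for some $b$. Then
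$$\Phi(0,\neg b)=\Phi(0,1)\wedge\Phi(\neg b,\neg b)=(0,b)\wedge(\neg b,\neg b)=0,$$
which forces $b=1$. Thus $\Phi$ fixes $(0,1)$ and every diagonal element. These generate $\mathbb B\times\mathbb B$, so $\Phi$ is the identity. ∎

**Remarks.**

1. The isomorphism $\Theta_{\mathbb N}:\mathcal P(X)/\mathcal I\to\mathcal P(E)/\mathcal J$ is induced by the finite-to-one map $\pi$. Its inverse is not trivial, by Theorem A(3). So trivial isomorphisms between Borel quotients are not even closed under inverses.
2. The known positive results force our ideals to be pathological, and this can be seen directly. Given nonnegative weights on $Z_S$ with divergent sum, push them forward by $\rho$ and apply (d) and (F3). This produces a member of $\mathcal I_S$ of infinite weight. Thus $\mathcal I_S$ is contained in no summable ideal, and it is pathological by [10, Theorem 11.2].

## 5. An application to $d$-intervals

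Fix $d$ disjoint copies of the real line. A *$d$-interval* is a union of $d$ nonempty compact intervals, one on each line. A *multipoint* consists of one point from each line.

Kaiser and Rabinovich [12] proved that if any $\lceil\log_2(d+2)\rceil$ or fewer members of a finite family of $d$-intervals have a common point, then some multipoint meets every member. Björner, Matoušek and Ziegler [2, §2.4] asked whether a constant independent of $d$ suffices; see [16, 22] for related work. It does not.

**Corollary D.** *For every $k$ there are $d$ and a finite family of $d$-intervals such that any $k$ or fewer members have a common point, but no multipoint meets every member.*

*Proof.* Take $X$ and $G$ from Theorem C with $s=k+1$, and let $m=2^ks$. Use the $d=|X|$ lines $\{x\}\times\mathbb R$.

For a multipoint $t\in\mathbb R^X$, define the colouring $c_t$ by $c_t(x,a)=1$ if and only if $a<t_x$. For each $x$, the set
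$$P_{t,x}=\{a\in[m]:(x,a)\in\operatorname{Ag}(G,c_t),\ a\ne t_x\}$$
lies strictly on one side of $t_x$. Let $D_t$ be the $d$-interval whose component on line $x$ is the convex hull of $P_{t,x}$. If $P_{t,x}$ is empty, use instead one point of $\{-1,-2\}\setminus\{t_x\}$.

There are only finitely many distinct sets $D_t$, and each multipoint $t$ misses $D_t$.

Given $t^1,\dots,t^k$, Theorem C provides $k+1$ points in one fibre $\{x\}\times[m]$ that lie in every $\operatorname{Ag}(G,c_{t^i})$. One of them differs from all the points $(x,t^i_x)$. It belongs to $D_{t^1}\cap\dots\cap D_{t^k}$. ∎
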